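# A Lévy–Khintchine theorem for polynomials of independent random variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all limit laws of degree-$d$ polynomials and U-statistics of null arrays of independent variables, for every $d$ and with no moment assumption. They are the laws of degree-$d$ polynomials in a Gaussian sequence and a Poisson process whose finite subsets carry independent marks. Equivalently, they are the laws that are infinitely divisible in a degree-$d$ sense. This identifies the closure in law of the Poisson chaoses, answering a question of Herry, Malicet and Poly, and extends their theorem to arbitrary i.i.d. inputs. The marks cannot be omitted: unlike Wiener chaos, Wiener–Poisson chaos is not closed in law.

## 1. Introduction

Let $X=(X_1,\dots,X_N)$ be independent, with values in arbitrary measurable spaces. A random variable or vector has *degree at most $d$* if it has the form
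$$F=\sum_{|A|\le d}f_A\big((X_i)_{i\in A}\big).$$
Put $\|Y\|_0=\mathbb E\min(1,|Y|)$, and let $F^I$ be obtained from $F$ by resampling the coordinates in $I$. A sequence $(F_n)$, each term having its own $X$ and $N$, is *null* if
$$\max_i\|F_n-F_n^{\{i\}}\|_0\to0 .$$
Without such a condition every law is a limit. For $d=1$ it is the classical condition that the summands be asymptotically constant. In that case the theorems of Khintchine, Lévy and Itô identify the limits with the infinitely divisible laws, and represent them by Gaussian and Poisson integrals. We prove the corresponding theorem in every degree.

### Previous results

The nonlinear problem goes back to Kolmogorov; see [HMP] for its history. Sevastyanov [Se] solved it for Gaussian quadratic forms.

Herry, Malicet and Poly [HMP] treated all degrees when the inputs are i.i.d., with a fixed law having finite moments of all orders. Every limit is then a polynomial in the inputs and in additional Gaussians. Their proof uses the invariance principle of [Ro, MOO], in a regime where no Poisson behaviour occurs. They single out the closure in law of the Poisson chaoses as "a question of high interest". Assaad [As] and Jones [Jo] have since determined the closure of each homogeneous Wiener chaos.

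Beyond the Gaussian regime there are limit theorems for particular statistics, such as [AT]. The closest classification result I know is that of Bhattacharya, Mukherjee and Mukherjee [BMM]. It concerns quadratic forms in sparse Bernoulli variables, with coefficients in $\{0,1\}$ and bounded mean, and places their limits in the weak closure of an explicit family. That family involves independent randomness on pairs of Poisson points, as does Kallenberg's theory of exchangeable random measures in the plane [Ka, Ch. 9].

### The limit objects

Let $\Pi$ be a unit-rate Poisson process on $\mathbb R_+$. Attach an independent uniform *mark* $U_A\in[0,1]$ to each finite $A\subset\Pi$ with $|A|\ge2$, and write $U^V=(U_A)_{A\subset V}$. Let $G=(G_1,G_2,\dots)$ be an independent standard Gaussian sequence.

A *marked sum of order $k$* is a random variable
$$\sum_{V\subset\Pi\cap[0,L],\ |V|=k}h(V,U^V),$$
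with $L<\infty$ and $h$ bounded and measurable. An *elementary polynomial of degree at most $d$* is a finite sum of products of a marked sum of some order $k\le d$ and a polynomial of degree at most $d-k$ in finitely many $G_j$. Let $\mathcal P_d$ be the closure of these under convergence in probability.

An array $(Y_A)$ indexed by finite subsets of $\mathbb N$ is *exchangeable* if its law is invariant under permutations of $\mathbb N$. It is *dissociated* if its restrictions to disjoint subsets of $\mathbb N$ are independent.

### Results

**Theorem 1.** *Let $d\ge1$. For a probability law $\rho$ on $\mathbb R^s$, the following are equivalent.*

* **(a)** *$\rho$ is the limit law of a null sequence of degree at most $d$.*
* **(b)** *$\rho$ is the limit law of U-statistics $\sum_{i_1<\dots<i_d\le n}h_n(X_{i_1},\dots,X_{i_d})$ with i.i.d. inputs and arbitrary symmetric kernels $h_n$.*
* **(c)** *$\rho$ is the limit law of multilinear polynomials of degree at most $d$ in i.i.d. Bernoulli$(p_n)$ variables, with $p_n\to0$.*
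* **(d)** *$\rho$ is the limit law of multiple Poisson integrals $I_d(f_n)$ with square-integrable kernels.*
* **(e)** *For every $N\ge d$, $\rho$ is the law of $\sum_{A\subset\{1,\dots,N\},\,|A|=d}Y_A$ for some dissociated exchangeable array indexed by the $d$-subsets of $\mathbb N$.*
* **(f)** *$\rho$ is the law of a vector with coordinates in $\mathcal P_d$.*

For $d=1$, (e) is infinite divisibility and (f) is the Lévy–Itô representation.

Square-integrable limits have an explicit expansion. Let $\mathcal C_r\subset L^2(\Pi,G)$ be the classical Wiener–Poisson chaos of order at most $r$. Let $f$ be a square-integrable function of $k$ points $t_1<\dots<t_k$ and their marks, with values in $L^2(\Pi,G)$. Call $f$ *full* if, for each of the $k$ points, integrating $f$ over the marks of the sets containing that point gives zero. For full $f$, put
$$J_k(f)=\sum_{V\subset\Pi,\ |V|=k}f(V,U^V)(\Pi\setminus V,G).$$
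The terms are orthogonal given $(\Pi,G)$, and $\mathbb EJ_k(f)^2=\|f\|^2$ by Mecke's formula [LP].

**Theorem 2.**

1. *A square-integrable $F$ lies in $\mathcal P_d$ if and only if $F=F_0+\sum_{k=2}^dJ_k(f_k)$, where $F_0\in\mathcal C_d$ and each $f_k$ is full with values in $\mathcal C_{d-k}$.*
2. *The limit laws of sums of multiple Poisson integrals of orders $0,\dots,d$ with second moment at most $1$ are exactly the laws of such $F$ with $\mathbb EF^2\le1$.*
3. *Let $K$ be Poisson with small mean $\lambda>0$, and let $\varepsilon_{ij}$ be fair signs, all independent. The law of $\sum_{i<j\le K}\varepsilon_{ij}$ is a limit of $L^2$-bounded double Poisson integrals. It is not the law of an element of $\mathcal C_r$ for any $r$.*

The last result removes all moment assumptions from the setting of [HMP].

**Theorem 3.** *Let $X_1,X_2,\dots$ be i.i.d. real variables with an arbitrary law, independent of $(\Pi,U,G)$. Let $\mathcal P_d(X)$ be the closure in probability of the span of the products $X^\beta F$, where $X^\beta$ is a monomial and $F\in\mathcal P_{d-|\beta|}$. Every limit law of polynomials $P_n(X)$ of degree at most $d$ is the law of an element of $\mathcal P_d(X)$. For a suitable law of $X_1$, all these laws occur.*

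The main implication is (a)⇒(f). Section 3 reduces it to $L^2$-bounded sequences with small influences. Sections 4 and 5 separate rare configurations from a Gaussian background. Section 6 shows that the minimal rare configurations become Poisson points, and that all remaining randomness becomes marks.

## 2. Preliminaries

Fix a free ultrafilter on $\mathbb N$. In Sections 2–6 and 9, limits in $n$ are taken along it, including the limit in the definition of "null". Every tight sequence of laws then converges. Any countable family of such limits is attained along a subsequence, so the usual limit theorems apply.

We usually suppress $n$. "Bounded" means uniformly in $n$, and constants $C$ do not depend on $n$. Sections 2–6 prove the following statement.

**Theorem 4.** *For $l=1,2,\dots$ let $(F^l_n)_n$ be a real, tight, null sequence of degree at most $d_l\le d$, with the same $X$ for all $l$. Then $(F_n^l)_l$ converges in law to a family $(F^l)_l$ with $F^l\in\mathcal P_{d_l}$.*

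**Approximation principle.** Say that $(F_n)$ is *approximable* by a class of sequences if, for each $\varepsilon>0$, the class contains $(H_n)$ with $\lim_n\|F_n-H_n\|_0\le\varepsilon$.

Suppose $\lim_n\|F_n^l-H_n^{l,q}\|_0\le1/q$, and that $(H_n^{l,q})_{l,q}$ converges in law to $(H^{l,q})_{l,q}$. Then $(H^{l,q})_q$ is Cauchy in probability, and $(F^l_n)_l$ converges in law to $(\lim_qH^{l,q})_l$. So it suffices to identify the joint limits of countable families of approximants.

**Gap principle.** If $\nu_n$ are measures on $[0,\infty)$ of bounded mass, there are positive $\delta_n\to0$ with
$$\lim_{\delta\downarrow0}\lim_n\nu_n((\delta_n,\delta])=0 .$$
Indeed, put $\phi(\delta)=\lim_n\nu_n((\delta,\infty))$. Take $\delta_n=1/m$, where $m\le n$ is the largest integer with $|\nu_n((1/m,\infty))-\phi(1/m)|\le1/m$, and $m=1$ if there is none. Then $\nu_n((\delta_n,\infty))\to\phi(0+)$.

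**Configurations and kernels.** By approximating the $f_A$ in probability, we may assume in Theorem 4 that each $X_i$ takes finitely many values.

A *site* is a pair $z=(i,a)$ with weight $\mu(z)=\mathbb P(X_i=a)>0$. A *configuration* $S$ is a set of sites with distinct indices. Its set of indices is $\operatorname{ind}S$, and $\mu(S)=\prod_{z\in S}\mu(z)$. We regard $X$ as a random configuration, so that $\mathbb P(S\subset X)=\mu(S)$. We write $X[S]$ for $X$ overwritten by $S$.

A *kernel* is a function $f$ on configurations that vanishes on those of size greater than $d$. Put $\|f\|^2=\sum_S\mu(S)f(S)^2$. The *section* $f_R$ is given by $f_R(T)=f(R\cup T)$ if $R$ and $T$ have no common index, and by $0$ otherwise. Thus
$$\sum_{H\supset R}\mu(H\setminus R)\|f_H\|^2\le2^d\|f_R\|^2. \tag{1}$$
A sequence of kernels has *small influences* if $\max_i\sum_{S:\,i\in\operatorname{ind}S}\mu(S)f(S)^2\to0$.

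Let $\xi_z=1_{\{z\in X\}}-\mu(z)$, and let $\zeta$ be an independent centered Gaussian vector with the same covariance as $\xi$. Write $\xi_i=(\xi_{(i,a)})_a$, and similarly $\zeta_i$. Put
$$Q(f;y)=\sum_Sf(S)y^S,\qquad y^S=\prod_{z\in S}y_z,\qquad Q(f)=Q(f;\xi).$$
The Hoeffding decomposition of a variable $F$ of degree at most $d$ defines its *Hoeffding kernel* $f$. It satisfies
$$F=\sum_{S\subset X}f(S)=Q(f),\qquad \|Q(f_R)\|_2=\|f_R\|,$$
$$\operatorname{Inf}_iF:=\mathbb E\operatorname{Var}_iF=\sum_{S:\,i\in\operatorname{ind}S}\mu(S)f(S)^2 .$$

We need a Rosenthal-type inequality, of the kind proved in [GLZ].

**Lemma 5.** *There is $A_d\ge1$ such that, if each $y_i$ is either $\xi_i$ or $\zeta_i$, then*
$$\mathbb EQ(f;y)^2\le\|f\|^2,\qquad \mathbb EQ(f;y)^4\le A_d\|f\|^2\max_R\|f_R\|^2 .$$

*Proof.* The first bound holds because the covariance of $y_i$ is at most $\operatorname{diag}(\mu(i,a))_a$. For $u,v_a$ in a Hilbert space and $V=\sum_av_ay_{(i,a)}$, expanding gives
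$$\mathbb E|u+V|^4\le|u|^4+10|u|^2\mathbb E|V|^2+2\mathbb E|V|^4\le\Big(|u|^2+5\sum_a\mu(i,a)|v_a|^2\Big)^2+32\sum_a\mu(i,a)|v_a|^4 .$$
The first term on the right is the fourth power of a Hilbert norm. Induction on $N$, for Hilbert-valued kernels, therefore yields
$$\mathbb E|Q(f;y)|^4\le\sum_R32^{|R|}\mu(R)\Big(\sum_T5^{|T|}\mu(T)|f_R(T)|^2\Big)^2 .$$
Now use (1) with $R=\emptyset$. ∎

## 3. Removing moment assumptions

**Lemma 6.** *For any event $E$ and $\theta>0$, the probability $p$ that $X$ contains some $S$ with $|S|\le d$ and $\mathbb P(E\mid S\subset X)>\theta$ is at most $2^d\theta^{-2}\mathbb P(E)$.*

*Proof.* When such an $S$ exists, select one and call it $T(X)$. Put $w(S)=\mathbb P(T(X)=S\mid S\subset X)$ and $W=\sum_{S\subset X}w(S)$. Then $\mathbb EW=p$ and $\mathbb E[W1_E]\ge\theta p$. For every $R$,
$$\sum_{S\supset R}w(S)\mu(S\setminus R)=\mathbb P(R\subset T(X))/\mu(R)\le1 .$$
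Grouping pairs $S,S'$ by their intersection gives $\mathbb EW^2\le2^dp$. By Cauchy–Schwarz, $\theta^2p^2\le2^dp\,\mathbb P(E)$. ∎

The next lemma truncates a variable without raising its degree. Iterated truncations of U-statistics appear, for example, in [LZ].

**Lemma 7.** *If $F$ has degree at most $d$ and $\mathbb P(|F|>1)\le\varepsilon$, there is $F'$ of degree at most $d$ with $\mathbb P(F'\ne F)\le C_d\varepsilon$ and $\|F'\|_2\le C_d$.*

*Proof.* Fix $\theta>0$ with $2^{d+2}\theta<1/(16A_d)$. For a reference value $x^\circ$ of $X$, put
$$h(S)=\sum_{R\subset S}(-1)^{|S\setminus R|}F(x^\circ[R]).$$
This vanishes for $|S|>d$. For $R\subset S$, let $S_R$ be $S$ with the sites outside $R$ replaced by those of $x^\circ$ with the same indices. Möbius inversion gives
$$F_S:=\sum_{T\subset X}h_S(T)=\sum_{R\subset S}(-1)^{|S\setminus R|}F(X[S_R]),\qquad F_\emptyset=F. \tag{2}$$

*Bad configurations.* Let $\mathcal D_0$ consist of the $S$ of size at most $d$ such that $\mathbb P(|F(X[S_R])|>1)>\theta$ for some $R\subset S$.

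Take $x^\circ$ at first to be an independent copy of $X$, and form a third copy by choosing each coordinate from $X$ or $x^\circ$ with a fair coin. Given $S\subset X$ and $R\subset S$, the third copy contains $S_R$ with probability at least $2^{-d}$. By Lemma 6, we can therefore fix $x^\circ$ so that $X$ contains a member of $\mathcal D_0$ with probability at most $4^d\theta^{-2}\varepsilon$.

Define $\mathcal D$ by downward recursion on $|S|\le d$. Put $S$ in $\mathcal D$ if $S\in\mathcal D_0$, or if, with probability greater than $\theta$, $X[S]$ contains a member of $\mathcal D$ that strictly contains $S$. Let $E_k$ be the event that $X$ contains a member of $\mathcal D_0$, or a member of $\mathcal D$ of size at least $k$. Lemma 6 gives $\mathbb P(E_k)\le(1+2^d\theta^{-2})\mathbb P(E_{k+1})$. Hence $\mathbb P(E_0)\le C_d\varepsilon$.

*Truncation.* Call $S$ *good* if it contains no member of $\mathcal D$. Put $h'=h1_{\rm good}$, $F'_S=\sum_{T\subset X}h'_S(T)$ and $F'=F'_\emptyset$. Then $F'=F$ off $E_0$. We claim that, for all $S$,
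$$\mathbb P(|F'_S|>2^d)\le2^{d+1}\theta. \tag{3}$$
If $S$ is not good or $|S|>d$, then $F_S'=0$. Otherwise (2) gives $\mathbb P(|F_S|>2^d)\le2^d\theta$, and $F'_S=F_S$ unless $X[S]$ contains some $D\in\mathcal D$. In that case $R=D\cap S$ is not in $\mathcal D$, and $R\subsetneq D\subset X[R]$. For each $R\subset S$ this has probability at most $\theta$. This proves (3).

*Second moments.* We bound $\|F'_S\|_2$ by downward induction on $|S|$. Let $f$ be the Hoeffding kernel of $F'_S-\mathbb EF'_S$, and let $\sigma=\|f\|$. For a nonempty index set $J$ disjoint from $\operatorname{ind}S$,
$$Q(f_{X_J})=\prod_{i\in J}(1-\mathbb E_i)F'_S=\prod_{i\in J}(1-\mathbb E_i)F'_{S\cup X_J},$$
where $\mathbb E_i$ integrates out $X_i$. By the induction hypothesis, all $\|f_R\|$ with $R\neq\emptyset$ are therefore at most some $K=K(d)$.

Suppose $\sigma>K$, and let $\Delta$ be the difference of two independent copies of $F'_S$. Then $\mathbb E\Delta^2=2\sigma^2$, and $\mathbb E\Delta^4\le16A_d\sigma^4$ by Lemma 5. Paley–Zygmund gives $\mathbb P(|\Delta|>\sigma)\ge1/(16A_d)$, so (3) forces $\sigma\le2^{d+1}$. Thus $\sigma\le\max(K,2^{d+1})$ in all cases. Finally, (3) and Chebyshev's inequality give $|\mathbb EF'_S|\le2^d+2\sigma$. ∎

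By scaling, for any tight sequence $(F_n)$ of degree at most $d$ and any $\varepsilon>0$, there is an $L^2$-bounded sequence $(F'_n)$ of degree at most $d$ with $\|F_n-F_n'\|_0\le\varepsilon$. By discretization this holds for general $X_i$ too. The Efron–Stein inequality then gives
$$\|F_n-F_n^I\|_0\le2\varepsilon+\Big(2\sum_{i\in I}\operatorname{Inf}_iF'_n\Big)^{1/2},\qquad\sum_i\operatorname{Inf}_iF_n'\le C_\varepsilon. \tag{4}$$

**Lemma 8.** *A tight null sequence of degree at most $d$ is approximable by sequences $Q(f)$ of degree at most $d$, where $f$ has bounded norm and small influences.*

*Proof.* Put $\mathcal E(H)=\mathbb EH^2+\sum_i\operatorname{Inf}_iH$. Take $F'_n$ as above, and $\lambda>0$ with $\lambda\mathcal E(F'_n)\le\varepsilon$ for all $n$. Let $H_n$ minimize
$$\|F_n-H\|_0+\lambda\mathcal E(H)$$
over the finite-dimensional space of variables of degree at most $d$. The minimum is at most $2\varepsilon$. So $H_n$ is $L^2$-bounded and within $2\varepsilon$ of $F_n$.

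Now freeze coordinate $i$ of $H_n$ at an independent sample of $X_i$. On average, this raises the first term by at most $\|F_n-F_n^{\{i\}}\|_0$, and lowers $\mathcal E$ by exactly $\operatorname{Inf}_iH_n$. By minimality, $\lambda\operatorname{Inf}_iH_n\le\|F_n-F_n^{\{i\}}\|_0$. Take $f$ to be the Hoeffding kernel of $H_n$. ∎

## 4. Sparse sums

A family $\mathcal S=\mathcal S_n$ of configurations of size at most $d$ is *sparse* if
$$\sup_R\sum_{S\in\mathcal S,\ S\supset R}\mu(S\setminus R)\le C\qquad\text{and}\qquad\max_i\sum_{S\in\mathcal S,\ i\in\operatorname{ind}S}\mu(S)\to0 .$$
For any set $D$ of sites we then have
$$\sum_{S\in\mathcal S}\mu(S\setminus D)\le2^{|D|}C. \tag{5}$$
In particular $\mu(\mathcal S):=\sum_{S\in\mathcal S}\mu(S)$ is bounded, and so is each moment of the number of members of $\mathcal S$ contained in $X$.

A *sparse sum of type $(j,m)$* is a sequence
$$Z=\sum_{S\in\mathcal S,\ S\subset X}Q(g^S)$$
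with the following properties.

* $\mathcal S$ is sparse, and its members have size $j$.
* Each kernel $g^S$ is supported on configurations of size $m$ that avoid $\operatorname{ind}S$.
* $\sup_S\|g^S\|\le C$, and $\epsilon_n:=\sup_S\sup_{R\ne\emptyset}\|g^S_R\|\to0$.

Sparse sums are bounded in $L^1$.

**Lemma 9.** *Let $f$ be supported on configurations of size at most $k$, with bounded norm and small influences. Then $Q(f)$ is approximable by finite sums of sparse sums of types $(j,m)$ with $j+m\le k$.*

*Proof.* We use induction on $k$, the case $k=0$ being trivial. We may assume that $f$ is supported on size exactly $k$.

First remove from $f$ every $S$ that contains some $R$ with $\|f_R\|>K$, assigning each removed $S$ to one such $R$. Since $\mathbb E|\xi^R|\le2^d\mu(R)$, independence and (1) bound the $L^1$ error by
$$2^d\sum_{R:\,\|f_R\|>K}\mu(R)\|f_R\|\le4^d\|f\|^2/K .$$
So we may assume that all sections of $f$ have norm at most $K$.

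Apply the gap principle to the measure that gives mass $\mu(S)f(S)^2$ to the point $\|f_R\|$, for each pair $R\subset S$. Fix $\delta>0$. Let $\tilde f$ be the restriction of $f$ to those $S$ having no subset $R$ with $\delta_n<\|f_R\|\le\delta$. Then $\lim_n\|f-\tilde f\|$ tends to $0$ with $\delta$, so it suffices to treat $Q(\tilde f)$.

Call $H\ne\emptyset$ *heavy* if $\|f_H\|>\delta$. The heavy sets form a sparse family. This follows by Markov's inequality from (1) and from
$$\sum_{H:\,i\in\operatorname{ind}H}\mu(H)\|f_H\|^2\le2^d\sum_{S:\,i\in\operatorname{ind}S}\mu(S)f(S)^2 .$$
Let $\mathcal S$ be the family of configurations of size at most $k$ that are unions of heavy sets, including the empty union. Each is a union of at most $k$ heavy sets. Summing over these one at a time with (5) shows that $\mathcal S$ is sparse.

Let $c(S)\in\mathcal S$ be the union of the heavy subsets of $S$. For $B\in\mathcal S$ put
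$$g^B(T)=\tilde f_B(T)1_{\{c(B\cup T)=B\}} .$$
Then $\|g^B\|\le K$. If $R\ne\emptyset$ and $g^B_R\neq0$, then $B\cup R$ is not heavy and $\|f_{B\cup R}\|\notin(\delta_n,\delta]$. Hence $\|g^B_R\|\le\delta_n$. So $Z=\sum_{B\in\mathcal S,\,B\subset X}Q(g^B)$ is a sum of sparse sums of types $(j,k-j)$.

Expanding $1_{\{B\subset X\}}=\prod_{z\in B}(\xi_z+\mu(z))$ gives $Z=Q(\tilde f)+Q(f^-)$, where
$$f^-(V)=\sum_{S\supsetneq V,\ S\setminus V\subset c(S)}\mu(S\setminus V)\tilde f(S).$$
In this sum $S=V\cup c(S)$, so by (5) the weights $\mu(S\setminus V)$ have bounded total. By Cauchy–Schwarz,
$$\mu(V)f^-(V)^2\le C\sum_{S\supset V}\mu(S)f(S)^2 .$$
Thus $f^-$ has bounded norm and small influences. It is supported on sizes less than $k$, so the induction hypothesis applies to it. ∎

**Lemma 10.** *The joint limit law of any countable family of sparse sums is unchanged when each $Q(g^S;\xi)$ is replaced by $Q(g^S;\zeta)$.*

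*Proof.* Both families are $L^1$-bounded, so it suffices to compare the characteristic functions of finite linear combinations. Such a combination has the same form as a sparse sum, with mixed sizes.

Following Lindeberg, replace $\xi_i$ by $\zeta_i$ for $i=1,2,\dots$ in turn, keeping the conditions $S\subset X$. Let $y$ be the hybrid vector at step $i$. We must compare $W+A+V(\xi_i)$ with $W+A+V(\zeta_i)$. Here $A$ collects the terms with $i\in\operatorname{ind}S$, and
$$V(y_i)=\sum_ay_{(i,a)}v_{(i,a)},\qquad v_z=\sum_{S\in\mathcal S,\ S\subset X}Q(g^S_{\{z\}};y).$$
The remainder $W$ and the coefficients $v_{(i,a)}$ are independent of $(X_i,\zeta_i)$. Also $A=0$ off the event $E_i$ that $X$ contains a member of $\mathcal S$ using index $i$, and $\sum_i\mathbb P(E_i)\le C$.

Put $b_i=\sum_a\mu(i,a)\mathbb E|v_{(i,a)}|^3$. Both versions of $V$ have third absolute moment at most $8b_i$, and their first two conditional moments agree. Write $e^{\mathrm iA}=1+(e^{\mathrm iA}-1)$. Taylor's formula for the first term and Hölder's inequality for the second bound the error at step $i$ by
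$$Cb_i+C\,\mathbb P(E_i)^{2/3}b_i^{1/3}.$$
By Hölder's inequality again, it remains to show that $\sum_ib_i\to0$.

Let $M$ be the number of members of $\mathcal S$ in $X$. Then $|v_z|^3\le M^2\sum_{S\subset X}|Q(g^S_{\{z\}};y)|^3$. Hence, with $D=S\cup S'\cup S''$,
$$\mathbb E|v_z|^3\le\sum_{S,S',S''\in\mathcal S}\mathbb P(D\subset X)\,\mathbb E\big[|Q(g^S_{\{z\}};y)|^3\,\big|\,D\subset X\big].$$
For $\operatorname{ind}R\subset\operatorname{ind}D$, let $w_D(R)$ be the value of $|\xi^R|$ on $\{D\subset X\}$. Then $\sum_Rw_D(R)\le3^{3d}$. Expand $Q$ in the coordinates fixed by the conditioning. Convexity, Lemma 5 and the inequality $\mathbb E|Y|^3\le(\mathbb EY^2\,\mathbb EY^4)^{1/2}$ bound the conditional expectation by
$$C\epsilon_n\sum_Rw_D(R)\big\|(g^S_R)_{\{z\}}\big\|^2 .$$
Finally $\sum_z\mu(z)\|(g^S_R)_{\{z\}}\|^2\le d\|g^S_R\|^2\le C$. So $\sum_ib_i\le C\epsilon_n\mathbb EM^3\to0$. ∎

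## 5. The Gaussian part

Write $\zeta$ as a linear image of a standard Gaussian vector $\gamma$, independent of $X$, in a Euclidean space $\mathsf H=\mathsf H_n$. The map $S\mapsto Q(g^S;\zeta)$ is an $L^2$-bounded polynomial in $\gamma$ of degree $m$, with values in $\mathsf K=\ell^2(\mathcal S,\mu)$. In this section $I_m$ denotes the multiple Wiener integral.

For $u\in\mathsf K\otimes\mathsf H^{\odot m}$, let $M_ru:\mathsf H^{\otimes r}\to\mathsf K\otimes\mathsf H^{\otimes(m-r)}$ be the operator of contraction with $u$.

* A bounded scalar sequence $I_m(u)$, with $m\ge1$, is *primitive* if $\|M_ru\|_{\rm op}\to0$ for $1\le r<m$.
* A bounded $\mathsf K$-valued sequence $I_m(u)$, with $m\ge0$, is *flat* if $\|M_ru\|_{\rm op}\to0$ for $1\le r\le m$.

We shall use the inequality
$$\|(M_ru)(M_ru)^*\|_{\rm HS}\le\|M_ru\|_{\rm op}\|u\|. \tag{6}$$
It shows that all proper contractions of a primitive sequence vanish in the limit. By the fourth moment theorem and its multivariate form [NP, PT], any countable family of primitive sequences therefore has a jointly Gaussian limit.

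The scalar case of the next lemma is the decomposition used in [As, Jo], with antecedents in [DS, HMP]. We need a vector-valued version.

**Lemma 11.** *Every $L^2$-bounded sequence of $\mathsf K$-valued polynomials of degree at most $m$ is approximable in $L^2$ by finite sums of products $\Gamma_1\cdots\Gamma_r\,p$ of total degree at most $m$, with each $\Gamma_i$ primitive and $p$ flat.*

*Proof.* We first show, by induction on $m$, that scalar polynomials are approximable in this way with $p$ constant.

The bounded sequences in $\mathsf H^{\odot m}$, modulo those tending to $0$, form a Hilbert space under $\lim_n\langle\cdot,\cdot\rangle$. Consider the closed span of the symmetrized products $a\odot b$ of bounded sequences of orders $r$ and $m-r$, for $1\le r<m$. An element orthogonal to this span is primitive, as we see by taking $a,b$ to be top singular vectors of its $r$-th contraction operator.

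By the product formula, $I_m(a\odot b)-I_r(a)I_{m-r}(b)$ is bounded and has degree less than $m$. Apply the induction hypothesis to this difference and to both factors. Hypercontractivity allows us to multiply the approximations.

In the vector case, argue in the same way in $\mathsf K\otimes\mathsf H^{\odot m}$, with $a\in\mathsf H^{\odot r}$, $b\in\mathsf K\otimes\mathsf H^{\odot(m-r)}$ and $1\le r\le m$. The orthogonal complement now consists of flat sequences, and $I_r(a)$ is covered by the scalar case. ∎

For any $\mathsf K$-valued error $e(\gamma)$,
$$\mathbb E\Big|\sum_{S\in\mathcal S,\ S\subset X}e(S;\gamma)\Big|\le\mu(\mathcal S)^{1/2}\,(\mathbb E\|e\|_{\mathsf K}^2)^{1/2}.$$
So, after the replacement in Lemma 10, a sparse sum of type $(j,m)$ is approximable by finite sums of terms
$$\Gamma_1\cdots\Gamma_r\sum_{S\in\mathcal S,\ S\subset X}p(S;\gamma),\qquad r\le m,\quad p\text{ flat}. \tag{7}$$

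**Lemma 12.** *Let $Z^l=\sum_{S\in\mathcal S^l,\,S\subset X}p^l(S;\gamma)$, with $\mathcal S^l$ sparse and $p^l$ flat. In the limit, $(Z^l)_l$ is independent of any countable family of primitive sequences. Moreover, its limit law is unchanged when $\gamma$ is frozen at suitable values $\gamma_n$, for which each $\|p^l(\cdot\,;\gamma_n)\|$ is bounded.*

*Proof.* For finitely supported $t$, put $\Psi_t(\gamma)=\mathbb E[\exp(\mathrm i\sum_lt_lZ^l)\mid\gamma]$. Then
$$\nabla\Psi_t=\sum_l\sum_{S\in\mathcal S^l}\mu(S)\,c_l(S,\gamma)\,\nabla p^l(S;\gamma),\qquad|c_l|\le|t_l| .$$
Write $p^l=I_m(u)$. The expected squared norm of the $l$-th term is at most
$$t_l^2\,\mu(\mathcal S^l)\Big(\sum_{S,S'}\mu(S)\mu(S')\,\mathbb E\langle\nabla p^l(S),\nabla p^l(S')\rangle^2\Big)^{1/2}.$$
By the product formula, the inner sum is at most $C\sum_{r=1}^m\|(M_ru)(M_ru)^*\|_{\rm HS}^2$. This tends to $0$ by (6). The Gaussian Poincaré inequality gives $\operatorname{Var}\Psi_t\to0$, which proves the independence.

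Enumerate the finitely supported rational $t$ as $t^1,t^2,\dots$. By Markov's inequality we can choose $\gamma_n$ so that
$$\sum_q2^{-q}|\Psi_{t^q}(\gamma_n)-\mathbb E\Psi_{t^q}|^2\to0,\qquad\sum_la_l\|p^l(\cdot\,;\gamma_n)\|^2\le C,$$
for suitable fixed $a_l>0$. The frozen sums are tight and have the same limiting characteristic function. ∎

## 6. The Poisson part

We use the Aldous–Hoover theorem [Ka, Ch. 7] in the following form. A dissociated exchangeable array, indexed by the nonempty sets $V\subset\mathbb N$ of size at most $d$ and taking values in a Polish space, has the law of
$$\Big(\varphi_{|V|}\big((U_A)_{\emptyset\ne A\subset V}\big)\Big)_V .$$
Here the $U_A$ are i.i.d. uniform, and each $\varphi_k$ is measurable and invariant under relabelling $V$.

**Proposition 13.** *For $l=1,2,\dots$ let $\mathcal S^l$ be a sparse family of configurations of size $j_l\le d$, and let $p^l$ be a deterministic kernel of bounded norm. Put $Z^l=\sum_{S\in\mathcal S^l,\,S\subset X}p^l(S)$. Then $(Z^l)_l$ converges in law to a family whose $l$-th member is a limit in probability of finite sums of marked sums of orders at most $j_l$.*

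*Proof.* We may assume that all $j_l\ge1$.

**Step 1: blocks.** Put
$$w(S)=\sum_lc_l1_{\{S\in\mathcal S^l\}},\qquad\kappa(R)=\sum_{S\supset R}w(S)\mu(S\setminus R).$$
Choose the constants $c_l>0$ to decrease so fast that $\kappa\le1$ and $\max_i\sum_{S:\,i\in\operatorname{ind}S}w(S)\mu(S)\to0$. Summing over all configurations $B$, we get
$$\sum_{B\supset R}\mu(B\setminus R)\kappa(B)\le2^d\kappa(R),\qquad\max_i\sum_{B:\,i\in\operatorname{ind}B}\mu(B)\kappa(B)\to0. \tag{8}$$
Let $\nu_n$ give mass $\mu(B)\kappa(B)$ to the point $\kappa(B)$, for each $B$. Take $\delta_n$ from the gap principle.

A *block* is an inclusion-minimal nonempty configuration $B$ with $\kappa(B)>\delta_n$. For fixed $\delta>0$, let $\mathcal B_\delta$ be the set of blocks with $\kappa(B)>\delta$. By (8), $\mathcal B_\delta$ is sparse. Nonempty proper subsets of blocks have $\kappa\le\delta_n$. So (8) also gives, for every set $D$ of sites,
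$$\sum_{B\in\mathcal B_\delta:\ B\cap D\ne\emptyset,\ B\not\subset D}\mu(B\setminus D)\le2^{|D|+d}\,\delta_n/\delta. \tag{9}$$

Each $S\in\mathcal S^l$ contains a block once $\delta_n<c_l$. Those containing a block outside $\mathcal B_\delta$ have total $\mu$-weight at most
$$\nu_n((\delta_n,\delta])/c_l. \tag{10}$$
Those containing two distinct intersecting members $B,B'$ of $\mathcal B_\delta$ have weight at most $c_l^{-1}\sum_{B,B'}\mu(B\cup B')$, which is $o(1)$ by (9). Since $\delta$ is arbitrary, the $S$ containing any two intersecting blocks have weight $o(1)$. Discard them, leaving $w$ and $\kappa$ unchanged.

Let $b(S)$ be the set of blocks contained in $S$. Let $S^-$ be their union, and $S^+=S\setminus S^-$. Since $S^+$ contains no block,
$$\kappa(R)\le\delta_n\qquad\text{for }\emptyset\ne R\subset S^+. \tag{11}$$
For a set $T$ of blocks, define
$$Y^l(T;x)=\sum_{S\in\mathcal S^l:\ b(S)=T,\ S^+\subset x}p^l(S).$$
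This vanishes for $|T|>j_l$. Moreover, $Z^l$ is the sum of $Y^l(T;X)$ over all sets $T$ of blocks contained in $X$. Let $Z^{l,\delta}$ be the same sum restricted to $T\subset\mathcal B_\delta$. By (10),
$$\lim_{\delta\downarrow0}\lim_n\mathbb P(Z^l\ne Z^{l,\delta})=0 .$$
It therefore suffices to find the joint limit of the $Z^{l,\delta}$, for $\delta$ in a sequence tending to $0$.

**Step 2: a dissociated array.** Put $\Lambda_n=\sum_{B\text{ block}}\mu(B)\kappa(B)\le2^d$ and $\Lambda=\lim_n\Lambda_n$. If $\Lambda=0$, then $\mu(\mathcal B_\delta)\to0$ and all the limits vanish. Assume $\Lambda>0$.

Independently of $X$, draw i.i.d. blocks $B_1,B_2,\dots$ with probabilities $\mu(B)\kappa(B)/\Lambda_n$. Form the array whose entry at $V$ is $\big(Y^l(\{B_v:v\in V\};X)\big)_l$, taken to be $0$ if these blocks are not distinct. Include $\kappa(B_v)$ in the entry at $\{v\}$. Denote the restriction of the array to $\{1,\dots,m\}$ by $\mathbf Y(B_1,\dots,B_m;X)$.

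The array is exchangeable. Its $l$-th components have $L^1$ norm at most $C\sum_{S\in\mathcal S^l}\mu(S)|p^l(S)|$, which is bounded. So it has a limit in law. We claim that the limit is dissociated.

Let $\psi$ be a bounded function of $\mathbf Y(B_1,\dots,B_m;X)$ involving finitely many $l$, and put $\Psi(X)=\mathbb E[\psi\mid X]$. Let $X'$ be $X$ with coordinate $i$ resampled. The value of $\psi$ changes only if some $S$ has $b(S)\subset\{B_1,\dots,B_m\}$, $i\in\operatorname{ind}S^+$, and $S^+$ contained in $X$ or in $X'$. Therefore
$$|\Psi(X)-\Psi(X')|\le C\big(r_i(X)+r_i(X')\big),\qquad r_i(x)=\sum_{S:\ i\in\operatorname{ind}S^+,\ S^+\subset x}w(S)\mu(S^-).$$
Two terms $S_1,S_2$ of $r_i(X)$ have $R=S_1^+\cap S_2^+\neq\emptyset$. Grouping by $R$ and using (11),
$$\sum_i\mathbb Er_i(X)^2\le d\sum_Sw(S)\mu(S)\sum_{\emptyset\ne R\subset S^+}\kappa(R)\le d\,2^d\delta_n .$$
By Efron–Stein, $\operatorname{Var}\Psi\to0$. Restrictions of the array to disjoint sets are independent given $X$, so the claim follows.

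Represent the limit by the Aldous–Hoover theorem. Write $\hat\kappa(U_{\{v\}})$ for the limit of $\kappa(B_v)$. Let $\hat\Pi$ be a Poisson process on $\{\hat\kappa>0\}\subset[0,1]$ with intensity $\Lambda\,du/\hat\kappa(u)$, and with independent uniform marks on its subsets of size at least $2$. Applying the functions $\varphi_k$ to its points and marks defines $\hat Y^l(T)$ for $T\subset\hat\Pi$. Put
$$\hat Z^{l,\delta}=\sum_{T\subset\hat\Pi\cap\{\hat\kappa>\delta\},\ 1\le|T|\le j_l}\hat Y^l(T).$$
The intensity is $\sigma$-finite, so $\hat\Pi$ can be realized as a measurable image of the restriction of $\Pi$ to an interval. Since $\{\hat\kappa>\delta\}$ has finite intensity, truncation shows that $\hat Z^{l,\delta}$ has the form required in the proposition.

It remains to show that $(Z^{l,\delta})$ converges in law to $(\hat Z^{l,\delta})$, for values of $\delta$ that are not atoms of the law of $\hat\kappa$.

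**Step 3: factorial moments.** For $\psi$ as above, we claim that
$$\mathbb E\sum_{\substack{B_1,\dots,B_m\in\mathcal B_\delta\\ \text{distinct, contained in }X}}\psi\big(\mathbf Y(B_1,\dots,B_m;X)\big)=\sum_{B_1,\dots,B_m\in\mathcal B_\delta}\prod_v\mu(B_v)\;\mathbb E\psi\big(\mathbf Y(B_1,\dots,B_m;X)\big)+o(1). \tag{12}$$
Tuples in which two blocks share an index contribute $o(1)$ to both sides. On the left this follows from (9) and (5), and on the right from the sparsity of $\mathcal B_\delta$.

For the other tuples, the two sides differ only in that the left uses $X[D]$ in place of $X$, where $D=\bigcup_vB_v$. This changes an entry $Y^l(T;\cdot)$ only if some $S\in\mathcal S^l$ with $b(S)=T$ shares an index with some $B_{v_0}\notin T$, and $S^+$ is contained in $X$ or in $X[D]$. We bound the two cases separately.

* If $S^+\subset X$, the weight is $\mu(S)\prod_{B_v\notin T}\mu(B_v)$. Its sum over $S$ and the blocks is $o(1)$ by the sparsity of $\mathcal B_\delta$, because $B_{v_0}$ must use an index of $S$.
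* If $S^+\subset X[D]$, the weight is at most $\mu(S)\prod_{B_v\notin T}\mu(B_v\setminus S)$. Here $B_{v_0}$ meets $S$, but is not contained in it, because $B_{v_0}\notin b(S)$. The sum is $o(1)$ by (9) and (5).

This proves (12).

With the random blocks of Step 2, the sum on the right of (12) equals
$$\Lambda_n^m\,\mathbb E\Big[\psi\prod_{v\le m}\frac{1_{\{\kappa(B_v)>\delta\}}}{\kappa(B_v)}\Big].$$
Suppose $\psi$ is almost surely continuous for the limit array. Then this expression converges. By Mecke's formula, its limit is the expected sum of $\psi$ over the $m$-tuples of distinct points of $\hat\Pi\cap\{\hat\kappa>\delta\}$.

**Step 4: convergence in law.** Take a continuous function, bounded by $1$, of finitely many $Z^{l,\delta'}$ with $\delta'\ge\delta$. Let $\mathcal N$ be the set of members of $\mathcal B_\delta$ contained in $X$. For $\mathcal A\subset\mathcal N$, let $\Phi(\mathcal A)$ be the value of our function when the sums are restricted to $T\subset\mathcal A$. Put
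$$\Delta\Phi(\mathcal A)=\sum_{\mathcal A'\subset\mathcal A}(-1)^{|\mathcal A\setminus\mathcal A'|}\Phi(\mathcal A').$$
Then $\Phi(\mathcal N)=\sum_{\mathcal A\subset\mathcal N}\Delta\Phi(\mathcal A)$, and
$$\Big|\Phi(\mathcal N)-\sum_{|\mathcal A|<M}\Delta\Phi(\mathcal A)\Big|\le2^M\binom{|\mathcal N|}M .$$
To see this, order $\mathcal N$ and group the omitted sets by their first $M$ elements. Each group sums to an $M$-fold difference of $\Phi$.

By Step 3, the expectation of the truncated sum converges to its analogue for $\hat\Pi$. The expectation of the error bound converges to $(2\lambda_\delta)^M/M!$, where $\lambda_\delta=\lim_n\mu(\mathcal B_\delta)$. The same error bound holds for $\hat\Pi$. Let $M\to\infty$. ∎

**Proof of Theorem 4.** By Lemmas 8–11 and the approximation principle, it suffices to find the joint limit of countably many terms (7). Those used for $F^l_n$ have $r+j\le d_l$, where $j$ is the size of the members of $\mathcal S$.

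The primitive factors converge jointly to centered Gaussians, which we realize in the closed linear span of $G$. By Lemma 12 and Proposition 13, the sums in (7) converge jointly, and independently of these Gaussians, to limits of marked sums of orders at most $j$. Each product therefore has its limit in $\mathcal P_{r+j}$. ∎

## 7. Proof of Theorem 1

We first show that marks can be simulated by deterministic kernels. This is the usual random-graph construction from the theory of graph limits.

**Removing marks.** Consider a statistic of a finite sample and of independent uniform marks on its subsets. The sample is either i.i.d. of fixed size, or Poisson with finite intensity. Give the points independent uniform colours in $\{1,\dots,M\}$. Replace the mark of each subset by $u(\text{its set of colours})$, where $u$ is a table of i.i.d. uniform variables.

For two independent samples sharing the table, all colours are distinct with probability tending to $1$ as $M\to\infty$. All their marks are then independent. So, for any bounded test function, its conditional expectation given the table has the correct limiting mean and vanishing variance. Hence there are deterministic tables for which the law converges to that of the original statistic.

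**(a)⇒(f).** This follows from Theorem 4.

**(f)⇒(c) and (d).** Sets of limit laws are weakly closed, so we may assume that the vector is elementary. Remove the marks as above. Replace each $G_j$ by $(\eta(A_j)-M)/\sqrt M$, where $\eta$ is a Poisson process and the $A_j$ are new disjoint sets of intensity $M$. This approximates $\rho$ by the laws of sums
$$\sum_{T\subset\eta,\ |T|\le d}h(T), \tag{13}$$
where $h$ is bounded and, after a measure isomorphism, $\eta$ is a unit-rate Poisson process on a bounded interval.

For (c), approximate $h$ in $L^1$ by step functions on a fine grid. With high probability no cell contains two points. The sum is then a multilinear polynomial in the indicators of the occupied cells.

For (d), write (13) as $\sum_{k\le d}I_k(f_k)$. For a new set $A$ of intensity $\varepsilon$, the variable $I_1(-1_A/\varepsilon)=1-\eta(A)/\varepsilon$ equals $1$ with probability $e^{-\varepsilon}$. Multiply $I_k(f_k)$ by $d-k$ such factors on disjoint sets. The result is an integral of order exactly $d$. Let $\varepsilon\to0$.

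**(d)⇒(e).** The argument also applies to sums of integrals of orders at most $d$. Fix $N\ge d$. By approximation, assume that the intensities are finite and the kernels bounded. Write the Poisson process as a sum of $N$ i.i.d. Poisson processes $X_1,\dots,X_N$. Then $F_n$ is a symmetric function of these, of degree at most $d$.

By tightness there is a nonnegative function $\Theta$, increasing to infinity, with $\sup_n\mathbb E\Theta(|F_n|)<\infty$. Averaging over an independent copy of $X$, we find reference values $x_n^\circ$ for which all the sequences $F_n(X_R,x^\circ_{n,R^c})$, $R\subset\{1,\dots,N\}$, are tight.

The expansion (2) then writes $F_n$ as a sum of tight terms, each depending on at most $d$ coordinates. Assign each term to a $d$-set containing its coordinates, and average over permutations. This gives
$$F_n=\sum_{|A|=d}\varphi_n(X_A),$$
with $\varphi_n$ symmetric and $\varphi_n(X_A)$ tight. Extend $X$ to an infinite i.i.d. sequence. Any subsequential limit of the arrays $(\varphi_n(X_A))_A$ is dissociated and exchangeable, which proves (e).

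**(e)⇒(b).** For each $N$, apply the Aldous–Hoover theorem and remove the marks. This gives U-statistics with sample size $N$ whose laws are arbitrarily close to $\rho$.

**(b)⇒(a).** By (4), some coordinate $i$ has $\|F_n-F_n^{\{i\}}\|_0\le C\varepsilon+C_\varepsilon n^{-1/2}$. By symmetry, all coordinates do.

**(c)⇒(a).** Resampling a coordinate changes it with probability at most $2p_n$. ∎

## 8. Proof of Theorem 2

In this section $I_k$ denotes the multiple Poisson integral.

**Part 1.** Let $F\in L^2$. Given $(\Pi,G)$, take the Hoeffding decomposition of $F$ in the marks. Group its terms by the union $V$ of the sets whose marks they involve. Each group is full on $V$. Mecke's formula then gives an orthogonal expansion $F=\sum_{k\ge0}J_k(f_k)$, in which $f_1=0$.

The full functions are spanned by the functions $f=\phi\otimes I_l(g)H(G)$ of the following kind: $\phi$ is full, $\phi$ and $g$ are bounded with bounded support, and $H$ is a product of Hermite polynomials of total degree $m$. For such $f$, the variable $J_k(f)$ is elementary of degree at most $k+l+m$. This proves the "if" direction, with approximation in $L^2$.

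Conversely, let $F\in\mathcal P_d\cap L^2$. For a finite set $T$ of added points, with fresh marks on the new subsets, put
$$D_TF=\sum_{R\subset T}(-1)^{|T\setminus R|}F(\Pi\cup R).$$
If $F$ is elementary, then $D_TF$ is a polynomial in $G$ of degree at most $d-|T|$, and it vanishes when $|T|>d$.

This property passes to limits in probability, for almost every $(T,\Pi,U)$. Indeed, by Mecke's formula, adding points with bounded locations is an absolutely continuous operation. Also, finite sums of Wiener chaoses are closed in probability [Ja, Ch. 6].

Now take $f$ as above. Mecke's formula and the identity $\mathbb E[YI_l(g)]=\int g(T)\,\mathbb ED_TY\,dT$ from [LP] give
$$\mathbb E[FJ_k(f)]=\iint g(T)\,\mathbb E\big[\phi(V,U^V)H(G)\,(D_TF)(\Pi\cup V)\big]\,dT\,dV .$$
We may replace $(D_TF)(\Pi\cup V)$ by $D_{V\cup T}F$. Each extra term omits a point of $V$, and so contributes zero because $\phi$ is full. The integral therefore vanishes when $m>d-k-l$. Thus $f_k$ takes values in $\mathcal C_{d-k}$, and $f_k=0$ for $k>d$.

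**Part 2.** Every limit law has the stated form, by the implications (d)⇒(e)⇒(f), Fatou's lemma and Part 1.

Conversely, such an $F$ is an $L^2$ limit of elementary polynomials with second moment less than $1$. For each of these, the approximations (13) have bounded fourth moments, so their second moments converge.

**Part 3.** The variable $Y=\sum_{i<j\le K}\varepsilon_{ij}$ is a marked sum of order $2$. Remove the marks using a random table of signs. The row averages of the table tend to $0$ in mean square. So the chaos components of orders $0$ and $1$ vanish in the limit, and $Y$ is a limit in law of $L^2$-bounded double integrals.

Suppose $H\in\mathcal C_r$ has the law of $Y$. A nonconstant element of a finite sum of Wiener chaoses has a density [Sh], whereas $H$ is integer-valued. Conditioning on $\Pi$ shows that $H$ does not depend on $G$. So $H=\sum_{k\le r}I_k(h_k)$ with $h_k$ symmetric. By Khintchine's inequality, $\|H\|_p\le\sqrt p\,\|K\|_p\le Cp^{3/2}$ for $p\ge2$.

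Let $u\ge0$ be bounded with bounded support, and put $L_\theta=e^{-\theta\int u}\prod_{t\in\Pi}(1+\theta u(t))$. Then
$$\mathbb E[HL_\theta]=\sum_{k\le r}\theta^k\langle h_k,u^{\otimes k}\rangle .$$
Take $p=\theta\log\theta$ and $q=p/(p-1)$. As $\theta\to\infty$,
$$\log\mathbb EL_\theta^q\le\int(1+\theta u)\big((1+\theta u)^{q-1}-1\big)=O(1).$$
Hölder's inequality gives $\mathbb E[HL_\theta]=O((\theta\log\theta)^{3/2})=o(\theta^2)$. Hence $\langle h_k,u^{\otimes k}\rangle=0$ for $k\ge2$, and $h_k=0$ by polarization. So $H$ is infinitely divisible.

A symmetric, integer-valued, infinitely divisible law is compound Poisson. The coefficient of $e^{2\mathrm it}$ in the logarithm of its characteristic function is therefore nonnegative. But, with $c=\cos t$,
$$\mathbb Ee^{\mathrm itY}=e^{-\lambda}\sum_{m\ge0}\frac{\lambda^m}{m!}c^{m(m-1)/2},$$
and so, uniformly in $t$,
$$\log\mathbb Ee^{\mathrm itY}=\frac{\lambda^2}2(c-1)+\frac{\lambda^3}6(c^3-3c+2)+\frac{\lambda^4}{24}(c^6-4c^3-3c^2+12c-6)+O(\lambda^5).$$
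The coefficient of $e^{2\mathrm it}$ is $\frac{\lambda^4}{24}\big(\frac{15}{64}-\frac34\big)+O(\lambda^5)$. This is negative for small $\lambda$, a contradiction. ∎

## 9. Proof of Theorem 3

By approximation, each $P_n$ involves finitely many variables. Put $F_n=P_n(X)$. For each $n$, relabel the variables so that $\|F_n-F_n^{\{i\}}\|_0$ is nonincreasing in $i$. By (4), and since $\sum_i\lim_n\operatorname{Inf}_iF_n'<\infty$,
$$\sup_n\|F_n-F_n^{\{i\}}\|_0\xrightarrow[i\to\infty]{}0,\qquad a_m:=\sup_{m'>m}\lim_n\|F_n-F_n^{(m,m']}\|_0\xrightarrow[m\to\infty]{}0. \tag{14}$$
Choose $m_n\to\infty$ so slowly that $\lim_n\|F_n-F_n^{(m,m_n]}\|_0\le a_m$ for every $m$.

Fix $m$, and split $X$ into
$$Y=(X_i)_{i\le m},\qquad Z=(X_i)_{m<i\le m_n},\qquad W=(X_i)_{i>m_n}.$$
Choose monomials $Y^\beta$, in order of increasing degree, that form a basis of the polynomials in $Y$ of degree at most $d$ modulo almost sure equality. Then
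$$F_n=\sum_\beta Y^\beta R_{n,\beta}(Z,W),\qquad\deg R_{n,\beta}\le d-|\beta| .$$
By linear independence and compactness of the unit sphere, there is $c>0$ with $\mathbb P(|\sum_\beta r_\beta Y^\beta|\ge c|r|)\ge c$ for every vector $r$. So any random vector $R$ independent of $Y$ satisfies
$$\mathbb P(|R|>t)\le c^{-1}\,\mathbb P\Big(\Big|\sum_\beta R_\beta Y^\beta\Big|>ct\Big). \tag{15}$$

Let $W^i$ be $W$ with coordinate $i$ resampled, and put
$$\tau_n(y,z)=\max_{i>m_n}\|P_n(y,z,W)-P_n(y,z,W^i)\|_0,$$
$$\sigma_n(y)=\max_{i>m_n}\|P_n(y,Z,W)-P_n(y,Z,W^i)\|_0 .$$
By (14) and (15), $\max_{i>m_n}\|R_{n,\beta}(Z,W)-R_{n,\beta}(Z,W^i)\|_0\to0$. Hence $\mathbb E\sigma_n(Y)\to0$. The triangle inequality gives
$$\tau_n(y,z)\le\sigma_n(y)+2\|P_n(y,z,W)-P_n(y,Z,W)\|_0 .$$
Therefore $\lim_n\mathbb E\tau_n(Y,Z)\le2a_m$. The left side does not depend on $m$, so it is $0$.

Take $\Theta$ as in Section 7. By Markov's inequality there are values $z_n$ with
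$$\lim_n\|F_n-P_n(Y,z_n,W)\|_0\le4a_m,\qquad\mathbb E\tau_n(Y,z_n)\to0,\qquad\sup_n\mathbb E\Theta(|P_n(Y,z_n,W)|)<\infty .$$
By (15), the coefficients $R_{n,\beta}(z_n,W)$ are tight and null.

Apply Theorem 4 to all these coefficients, for all $m$ and $\beta$ at once. They converge jointly to elements of $\mathcal P_{d-|\beta|}$. They depend only on $W$, so in the limit they are independent of $(X_1,X_2,\dots)$. The approximation principle now shows that the limit law is that of an element of $\mathcal P_d(X)$.

For the last assertion, let $X_1$ have one of Doeblin's universal laws. Such a law lies in the domain of partial attraction of every infinitely divisible law [Fe, §XVII.9]. Affine forms in disjoint groups of variables then approximate any finite family of independent Poisson variables. They can be chosen independent of any given finite set of the $X_i$.

The proof of (f)⇒(c) approximates any finite family of elementary polynomials, jointly in law and without raising their degrees, by polynomials in independent Poisson cell counts. Hence every law in $\mathcal P_d(X)$ is a limit. ∎

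## References

* [As] O. J. Assaad, *Weak limits of multiple Wiener integrals: representation, extraction, and realization*, arXiv:2608.12492.
* [AT] F. Avram, M. Taqqu, *Symmetric polynomials of random variables attracted to an infinitely divisible law*, Probab. Theory Related Fields 71 (1986).
* [BMM] B. Bhattacharya, S. Mukherjee, S. Mukherjee, *Asymptotic distribution of Bernoulli quadratic forms*, arXiv:1912.12276.
* [DS] A. De, R. Servedio, *Efficient deterministic approximate counting for low-degree polynomial threshold functions*, STOC 2014.
* [Fe] W. Feller, *An Introduction to Probability Theory and Its Applications*, Vol. II, 2nd ed., Wiley, 1971.
* [GLZ] E. Giné, R. Latała, J. Zinn, *Exponential and moment inequalities for U-statistics*, High Dimensional Probability II, 2000.
* [HMP] R. Herry, D. Malicet, G. Poly, *Limit distributions for polynomials with independent and identically distributed entries*, arXiv preprint, December 2024.
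* [Ja] S. Janson, *Gaussian Hilbert Spaces*, Cambridge, 1997.
* [Jo] C. Jones, *Regularity lemma for Gaussian polynomials*, arXiv:2610.16180.
* [Ka] O. Kallenberg, *Probabilistic Symmetries and Invariance Principles*, Springer, 2005.
* [LP] G. Last, M. Penrose, *Lectures on the Poisson Process*, Cambridge, 2017.
* [LZ] R. Latała, J. Zinn, *Necessary and sufficient conditions for the strong law of large numbers for U-statistics*, Ann. Probab. 28 (2000).
* [MOO] E. Mossel, R. O'Donnell, K. Oleszkiewicz, *Noise stability of functions with low influences: invariance and optimality*, Ann. of Math. 171 (2010).
* [NP] D. Nualart, G. Peccati, *Central limit theorems for sequences of multiple stochastic integrals*, Ann. Probab. 33 (2005).
* [PT] G. Peccati, C. Tudor, *Gaussian limits for vector-valued multiple stochastic integrals*, Séminaire de Probabilités XXXVIII, 2005.
* [Ro] V. Rotar', *Limit theorems for polylinear forms*, J. Multivariate Anal. 9 (1979).
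* [Se] B. Sevastyanov, *A class of limit distributions for quadratic forms of normal stochastic variables*, Theory Probab. Appl. 6 (1961).
* [Sh] I. Shigekawa, *Derivatives of Wiener functionals and absolute continuity of induced measures*, J. Math. Kyoto Univ. 20 (1980).
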